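\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Assume}[Theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{Rem}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The Gross--Pitaevskii formula for high moments and\\ the upper tail of the two-dimensional KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
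In the subcritical regime, the partition function $Z_T$ of the two-dimensional continuum directed polymer is asymptotically log-normal. We prove that its moments follow the log-normal formula for all orders $q=o(\log T)$. For $q\sim\kappa\log T$ they are given instead by an integral of \emph{attractive Gross--Pitaevskii energies} in a harmonic trap, up to an explicit threshold $\kappa_*$ at which the replicas collapse. We deduce the complete upper-tail rate function, at speed $(\log T)^2$, of the KPZ height $\log Z_T$. The main step is a derivation of the Gross--Pitaevskii formula, with the sharp stability threshold, for trapped planar bosons whose attraction has a range that is exponentially small in the particle number.
\end{abstract}

\section{Introduction}

This article answers two questions, one about directed polymers and one about Bose gases. Both can be phrased in terms of many planar Brownian motions which are rewarded for meeting each other. We introduce them here and discuss their history in Section~\ref{sec:background}.

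Let $B$ be a Brownian motion in $\R^2$ with generator $\Delta$, started at the origin, with expectation $\E$ and transition density $\mathsf p_t(x)=(4\pi t)^{-1}\e^{-|x|^2/4t}$. Let $v=\varphi\star\varphi$, where $\varphi$ is a smooth even probability density supported in $\{|x|\le\frac12\}$. Under a second measure $\bP$, let $\xi$ be a centered Gaussian noise with covariance $\delta_0(t-s)v(x-y)$. Fix $\hat\beta\in(0,1)$ and, for $T>1$, set
\begin{equation}\label{g}
L=\log T,\qquad g=\frac{8\pi\hat\beta^2}{L}.
\end{equation}
The partition function of the continuum directed polymer is
\begin{equation}
Z_T=\E\big[\mathcal M_{[0,T]}\big],\qquad\text{where}\quad
\mathcal M_I=\exp\Big(\sqrt g\int_I\xi(t,B_t)\,\d t-\frac g2v(0)|I|\Big).
\end{equation}
By scaling and time reversal, $\log Z_T$ has the law of the height, at time one, of the two-dimensional KPZ equation with flat initial data and with noise mollified on the scale $T^{-1/2}$. For an integer $N$ and independent copies $B^1,\dots,B^N$ of $B$,
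\begin{equation}\label{replica}
\bE[Z_T^N]=\E\Big[\exp\Big(g\sum_{1\le i<j\le N}\int_0^Tv(B^i_t-B^j_t)\,\d t\Big)\Big].
\end{equation}

Caravenna, Sun and Zygouras \cite{CSZ17} showed that $\hat\beta=1$ is critical. Below this value, $\log Z_T$ converges in law to a Gaussian variable with mean $-\lambda^2/2$ and variance
\[
\lambda^2=\log\frac1{1-\hat\beta^2}.
\]
This suggests that
\begin{equation}\label{lognormal}
\log\bE[Z_T^N]\sim\lambda^2\binom N2 .
\end{equation}
For the lattice polymer, \eqref{lognormal} has been established for orders up to a multiple of $\sqrt{\log T}$ \cite{LZ23,CZ23,CZ24,CN25}. The first question is how far \eqref{lognormal} extends, and what replaces it afterwards. For the model above we show that it holds whenever $N=o(\log T)$, and we compute the asymptotics for $N\sim\kappa\log T$, see Theorem~\ref{thm:mom}. The resulting large deviations of $\log Z_T$ are the content of Theorem~\ref{thm:tail}.

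\medskip\noindent
\emph{The attractive Bose gas}: in self-similar coordinates, the Brownian motions in \eqref{replica} become particles in a harmonic trap, and at time $t$ their interaction has range $t^{-1/2}$. This leads to the Hamiltonian
\begin{equation}\label{HN}
H_N(g,R)=\sum_{i=1}^N\big(-\Delta_i+W(x_i)\big)-g\sum_{1\le i<j\le N}v_R(x_i-x_j),\qquad v_R(x)=R^{-2}v(x/R),
\end{equation}
with $g$ of order $1/N$ and $R$ exponentially small in $N$. This is the planar \emph{Gross--Pitaevskii regime}. The ground-state energy of the attractive gas has been found for $R=\e^{-N^\gamma}$ with $\gamma<1$ \cite{JV}. The second question is what happens at $\gamma=1$. Theorem~\ref{thm:GP} shows that both the coupling constant and the threshold for stability change there, and identifies them.

\section{Main results}

\subsection{The Gross--Pitaevskii formula for attractive interactions}

Let $a_*\approx11.70$ be the sharp constant in the Gagliardo--Nirenberg inequality
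\begin{equation}\label{GN}
\frac{a_*}2\|\phi\|_4^4\le\|\nabla\phi\|_2^2\,\|\phi\|_2^2,\qquad\phi\in H^1(\R^2).
\end{equation}
Equality holds for the positive radial solution $Q$ of $-\Delta Q+Q=Q^3$, which decays exponentially, and $a_*=\|Q\|_2^2$, see \cite{We83}. For $a\ge0$ define
\begin{equation}
\mathscr E_a(\phi)=\|\nabla\phi\|_2^2+\ip{W,|\phi|^2}-\frac a2\|\phi\|_4^4,\qquad
\chi_W(a)=\inf_{\phi\in H^1(\R^2),\ \|\phi\|_2=1}\mathscr E_a(\phi).
\end{equation}
In this subsection and in Section~\ref{sec:pfGP} we allow more general $v$ and $g$ than in the introduction.

\begin{Assume}\label{ass}
The trap, the interaction and the parameters satisfy the following.
\begin{itemize}
\item $W\colon\R^2\to\R$ is continuous and $W(x)\to\infty$ as $|x|\to\infty$.
\item $v$ is a bounded even probability density supported in the unit disc.
\item The parameters $g>0$ and $R\in(0,1]$ depend on $N$ in such a way that
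\[
Ng\to b\in(0,\infty),\qquad\frac1N\log\frac1R\to\ell\in[0,\infty),\qquad b\ell<4\pi .
\]
\end{itemize}
\end{Assume}

Write $E_N(g,R)$ for the bottom of the spectrum of $H_N(g,R)$ on $L^2(\R^{2N})$. Our trial states are symmetric, so the next theorem holds equally on the bosonic subspace.

\begin{Theorem}\label{thm:GP}
Let Assumption~\ref{ass} hold, suppose that $R\to0$, and put
\begin{equation}\label{a}
a=\frac b{1-b\ell/4\pi}.
\end{equation}
\begin{enumerate}
\item[(i)] If $a<a_*$, then $E_N(g,R)/N\to\chi_W(a)$. If $a>a_*$, then $E_N(g,R)/N\to-\infty$.
\item[(ii)] Suppose that $a<a_*$ and that $\mathscr E_a$ has, up to a phase, a unique normalized minimizer $\phi_*$. If $\Psi_N$ is normalized and has energy $E_N(g,R)+o(N)$, then
\[
\frac1N\sum_{k=1}^N\big\langle\Psi_N,(|\phi_*\rangle\langle\phi_*|)_k\Psi_N\big\rangle\to1 .
\]
\end{enumerate}
\end{Theorem}

\subsection{High moments and the upper tail}

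We return to the setting of the introduction. Let $\chi=\chi_{W_0}$ be the Gross--Pitaevskii energy in the trap
\[
W_0(x)=\frac{|x|^2}{16}-\frac12 .
\]
For $\kappa\ge0$ and $u\in[0,1]$ put
\begin{equation}
a_\kappa(u)=\frac{8\pi\kappa\hat\beta^2}{1-u\hat\beta^2},\qquad
\kappa_*=\frac{a_*}{8\pi}\,\frac{1-\hat\beta^2}{\hat\beta^2},
\end{equation}
so that $a_{\kappa_*}(1)=a_*$. Finally, define
\begin{equation}
\Lambda(\kappa)=-\kappa\int_0^1\chi\big(a_\kappa(u)\big)\,\d u,\qquad0\le\kappa\le\kappa_* .
\end{equation}

\begin{Theorem}\label{thm:mom}
Fix $\hat\beta\in(0,1)$ and let $T\to\infty$.
\begin{enumerate}
\item[(i)] If $N\ge2$ is an integer with $N=o(\log T)$, then \eqref{lognormal} holds.
\item[(ii)] If $q$ is real and $q/\log T\to\kappa\in(0,\kappa_*)$, then
\[
\frac1{(\log T)^2}\log\bE[Z_T^q]\to\Lambda(\kappa).
\]
\item[(iii)] If $q/\log T\to\kappa\in(\kappa_*,\infty)$, then
\[
\frac1{\log T}\log\log\bE[Z_T^q]\to\min\Big\{1,\frac{8\pi}{a_*}(\kappa-\kappa_*)\Big\}.
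\]
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm:tail}
Fix $\hat\beta\in(0,1)$. For every $x>0$,
\begin{equation}\label{LDP}
\lim_{T\to\infty}\frac1{(\log T)^2}\log\bP\big(\log Z_T\ge x\log T\big)=-I(x),\qquad
I(x)=\max_{0\le\kappa\le\kappa_*}\{\kappa x-\Lambda(\kappa)\}.
\end{equation}
Moreover, if $y\to\infty$ and $y=o(\log T)$, then $\log\bP(\log Z_T\ge y)\sim-y^2/(2\lambda^2)$.
\end{Theorem}

The left derivative $\Lambda'(\kappa_*)$ is finite by Lemma~\ref{lem:Lambda}. Hence $I$ is affine, with slope $\kappa_*$, on $[\Lambda'(\kappa_*),\infty)$. None of the limits depends on the mollifier $\varphi$.

\section{Background and motivation}\label{sec:background}

\subsection{Attractive bosons in the plane}

For repulsive potentials, the planar Gross--Pitaevskii formula is due to Lieb, Seiringer and Yngvason \cite{LSY01}. In that case one may discard part of the interaction in a lower bound. For attractive potentials this is not allowed, and even the estimate $E_N\ge-CN$ is delicate. For $R=N^{-\gamma}$, stability and convergence of the energy were proved by Lewin, Nam and Rougerie \cite{LNR17} in a range of exponents reaching beyond $\frac12$, and by Nam and Rougerie \cite{NR20} for $\gamma<1$. Junge and Visconti \cite{JV} reached all polynomial scalings, and also $R=\e^{-N^\gamma}$ with $\gamma<1$. These works allow potentials of mixed sign, which we do not.

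In all of them $\ell=0$, so the coupling is the Born approximation $b$ and the gas is stable for $b<a_*$. Theorem~\ref{thm:GP} shows that both conclusions fail when $\ell>0$. The threshold is then $b=a_*/(1+a_*\ell/4\pi)$.

\subsection{Moments of two-dimensional polymers}

For the lattice polymer, Lygkonis and Zygouras \cite{LZ23} proved that each fixed moment converges throughout the subcritical regime. Growing moments were first studied by Cosco and Zeitouni, who proved upper bounds \cite{CZ23} and lower bounds \cite{CZ24} of the form \eqref{lognormal}. Cosco and Nakajima \cite{CN25} improved the upper bounds and deduced tail estimates with a Gaussian rate function. One motivation is the maximum of the polymer field, see \cite{CNZ25}. To our knowledge, the existing moment asymptotics are confined to orders $O(\sqrt{\log T})$. We know of no earlier identification of a non-Gaussian upper-tail rate function in the subcritical regime, on the lattice or in the continuum.

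\subsection{The method and its origin}

Our starting point is the work of Adams, Mukherjee and Vogel \cite{AMV} on trapped Brownian motions which repel each other through their intersection local times. They replace the contact interaction by a mollified one and estimate the error in Fourier space. Each of the two paths supplies a resolvent $(1+|p|^2)^{-1}$. The product of the two is integrable, so high frequencies contribute little. The mollified model is then solved variationally. For the lower bound they use a stationary tilted diffusion, entered during one unit of time.

In \eqref{replica} the two paths must meet at the \emph{same} time. They then supply only one resolvent, whose integral diverges logarithmically, and the mollification error is not small. Our main observation is that the divergent part can be charged to the pair of particles with the two largest momenta (Lemma~\ref{lem:fast}). Since there is only one such pair, no kinetic energy is used twice. This step produces the renormalized coupling \eqref{a}. What remains obeys a two-resolvent estimate of the kind used in \cite{AMV}, uniformly over all length scales (Lemma~\ref{lem:moll}), and can therefore be mollified.

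\subsection{Remarks and related literature}

\begin{Rem}[Other borrowed tools]
Trading kinetic energy for a softer potential goes back to Dyson \cite{Dy57}, and the use of high momenta alone for this purpose to \cite{LSS05}. Both concern repulsive potentials. Lemma~\ref{lem:MF} is a version of an argument of L\'evy-Leblond \cite{LL69}, see also \cite{Le15}. The localization in Proposition~\ref{prop:low} is the localization of large matrices of \cite{LS01}. The link between scale-invariant contact interactions and harmonic traps is familiar in physics \cite{NS07}. For the one-dimensional KPZ equation, the upper tail was derived from real moments in \cite{DT21}.
\end{Rem}

\begin{Rem}[Point interactions]
At $\hat\beta=1$, the moments are governed by bosons with point interactions, see \cite{GN25,LW26}. Hammer and Son \cite{HS04} predicted that the binding energy of $N$ such bosons grows exponentially at rate $8\pi/a_*$. This was recently proved by Frank and Seiringer \cite{FS26}, who also discuss weakly interacting bosons. Theorem~\ref{thm:mom}(iii) is a finite-range counterpart of that law, included to complete the picture. Our main results concern the stable side $a<a_*$, and the proofs do not use \cite{FS26}.
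\end{Rem}

\begin{Rem}[Scope]
We do not treat the lattice polymer. We also leave out the borderline values $a=a_*$ in Theorem~\ref{thm:GP} and $\kappa=\kappa_*$ in Theorem~\ref{thm:mom}.
\end{Rem}

\section{Proof of Theorem~\ref{thm:GP}}\label{sec:pfGP}

Write $p_k=-\mathrm i\nabla_k$, $K=\sum_kp_k^2$, $v_{ij}=v_R(x_i-x_j)$ and $V=\sum_{i<j}v_{ij}$. Functions of the momenta are Fourier multipliers. Operator inequalities are meant in the sense of quadratic forms, and $\ip X_\psi=\ip{\psi,X\psi}$.

Given a pair $i<j$, we use as coordinates $r_{ij}=(p_i-p_j)/2$, the sum $p_i+p_j$, and the remaining momenta. A \emph{fibre} is obtained by fixing all coordinates except $r_{ij}$. The operator $v_{ij}$ acts within each fibre, as multiplication by $v_R$ in the variable conjugate to $r_{ij}$. The following lemma is applied fibre by fibre.

\begin{Lemma}
Let $f\in H^1(\R^2)$ have unitary Fourier transform $\tilde f$ vanishing outside a set $\Omega$. For every positive weight $\omega$,
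\begin{equation}\label{tr1}
\int v_R|f|^2\le\frac1{4\pi^2}\int_\Omega\frac{\d r}{\omega(r)}\ \int\omega|\tilde f|^2 .
\end{equation}
If $\Omega\subset\{|r|\ge1\}$, then
\begin{equation}\label{tr2}
\int v_R|f|^2\le c_R\int2r^2|\tilde f(r)|^2\,\d r,\qquad c_R=\frac1{4\pi}\log\frac1R+\frac12\|v\|_\infty .
\end{equation}
\end{Lemma}

\begin{proof}
We have $\int v_R|f|^2\le\|f\|_\infty^2\le(2\pi)^{-2}\|\tilde f\|_1^2$, so \eqref{tr1} follows from Cauchy--Schwarz. For \eqref{tr2}, split $\tilde f$ at $|r|=1/R$, and let $t_1,t_2$ be the integrals of $2r^2|\tilde f|^2$ over the inner and outer regions. By \eqref{tr1} with $\omega=2r^2$, the inner part satisfies \eqref{tr2} with the constant $c_1=\frac1{4\pi}\log\frac1R$. Since $v_R\le R^{-2}\|v\|_\infty$, the outer part satisfies it with $c_2=\frac12\|v\|_\infty$. Now use $(\sqrt{c_1t_1}+\sqrt{c_2t_2})^2\le(c_1+c_2)(t_1+t_2)$.
\end{proof}

\subsection{Renormalization and mollification of the interaction}

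Fix $\mu\ge1$ and set
\[
\cK=K+N\mu,\qquad\sigma=\cK/N,\qquad
\cK_{ij}=\cK-2r_{ij}^2=\tfrac12(p_i+p_j)^2+\sum_{k\ne i,j}p_k^2+N\mu .
\]
Note that $\cK_{ij}$ is constant on the fibres of the pair $i<j$. Define
\[
D_{ij}=\{r_{ij}^2>4\cK_{ij}\},\qquad\Pi_{ij}=1-\1_{D_{ij}},\qquad\cB=\sum_{i<j}\Pi_{ij}v_{ij}\Pi_{ij}.
\]
On $D_{ij}$, both $|p_i|$ and $|p_j|$ are at least $|r_{ij}|-(\cK_{ij}/2)^{1/2}>|r_{ij}|/2$, and $\cK<\frac94r_{ij}^2$. This gives the first of the following two facts. The second is immediate from the definition.
\begin{align}
\min\{p_i^2,p_j^2\}&>\max\{\cK_{ij},\cK/9\}&&\text{on }D_{ij},\label{onD}\\
\cK_{ij}\le\cK&\le9\cK_{ij}&&\text{off }D_{ij}.\label{offD}
\end{align}

\begin{Lemma}\label{lem:fast}
Let $K^\uparrow=\sum_kp_k^2\,\1\{p_k^2>\max\{\mu,\cK/9\}\}$. If $\theta>gc_R$, then
\[
gV\le\theta K^\uparrow+g_\theta\cB,\qquad\text{where}\quad\frac1{g_\theta}=\frac1g-\frac{c_R}\theta .
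\]
\end{Lemma}

\begin{proof}
Fix $\psi$ and a pair $i<j$. Put $y=\|v_{ij}^{1/2}\1_{D_{ij}}\psi\|$ and $z=\|v_{ij}^{1/2}\Pi_{ij}\psi\|$. Since $c_R/\theta+1/g_\theta=1/g$, Cauchy--Schwarz and \eqref{tr2} give
\[
g\ip{v_{ij}}_\psi\le g(y+z)^2\le\frac\theta{c_R}y^2+g_\theta z^2\le\theta\ip{2r_{ij}^2\1_{D_{ij}}}_\psi+g_\theta z^2 .
\]
By \eqref{onD}, on $D_{ij}$ the momenta $|p_i|$ and $|p_j|$ strictly exceed all the others. Hence the sets $D_{ij}$ are pairwise disjoint. As $2r_{ij}^2\le p_i^2+p_j^2$, a second use of \eqref{onD} yields $\sum_{i<j}2r_{ij}^2\1_{D_{ij}}\le K^\uparrow$. Summing over the pairs finishes the proof.
\end{proof}

Next we mollify $\cB$. For $\tau\ge0$ let $P_k=\1\{p_k^2\le\tau\}$. We call the particle $k$ \emph{slow} if $P_k=1$ and \emph{fast} otherwise. Put
\[
V_\tau=\sum_{i<j}P_iP_jv_{ij}P_iP_j,\qquad
\cB_\tau=\sum_{i<j}\Pi_{ij}(1-P_iP_j)v_{ij}(1-P_iP_j)\Pi_{ij}.
\]
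If $\1_{D_{ij}}P_iP_j\psi=0$ for all pairs, then for every $\rho>0$
\begin{equation}\label{split}
\ip\cB_\psi\le(1+\rho)\ip{V_\tau}_\psi+(1+\rho^{-1})\ip{\cB_\tau}_\psi .
\end{equation}

\begin{Lemma}\label{lem:moll}
For every $\tau\ge0$,
\[
\cB_\tau\le3N\Big(\frac\sigma{\sigma+\tau}\Big)^{1/2}\sum_k(p_k^2+\sigma)(1-P_k)\le6N\Big(\frac\sigma{\sigma+\tau}\Big)^{1/2}\cK .
\]
In particular, $\cB=\cB_0\le6N\cK$.
\end{Lemma}

\begin{proof}
On a fibre of the pair $i<j$, the number $\sigma'=\cK_{ij}/N$ is constant. We apply \eqref{tr1} with the weight $\omega=(p_i^2+\sigma')(p_j^2+\sigma')/\sigma'$. By Cauchy--Schwarz,
\[
\int\frac{1-P_iP_j}\omega\,\d r_{ij}\le2\sigma'\Big(\int_{p^2>\tau}\frac{\d p}{(p^2+\sigma')^2}\Big)^{1/2}\Big(\int_{\R^2}\frac{\d p}{(p^2+\sigma')^2}\Big)^{1/2}=2\pi\Big(\frac{\sigma'}{\sigma'+\tau}\Big)^{1/2}.
\]
Off $D_{ij}$ we have $\sigma'\le\sigma\le9\sigma'$ by \eqref{offD}. Therefore
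\[
\cB_\tau\le\frac9{2\pi}\Big(\frac\sigma{\sigma+\tau}\Big)^{1/2}\sum_{i<j}(1-P_iP_j)\frac{(p_i^2+\sigma)(p_j^2+\sigma)}\sigma .
\]
Every pair which contributes contains a fast particle, and $\sum_j(p_j^2+\sigma)\le2N\sigma=2\cK$. Both inequalities follow, since $9/\pi<3$.
\end{proof}

\subsection{The lower bound on the energy}

We first treat the mollified interaction. For a bounded self-adjoint operator $A$ on $L^2(\R^2)$ and $0<\alpha\le\theta a_*$, let
\[
h=\theta p^2+A,\qquad e=e(\theta,A,\alpha)=\inf_{\|\phi\|_2=1}\Big\{\ip{\phi,h\phi}-\frac\alpha2\|\phi\|_4^4\Big\}.
\]
By \eqref{GN} and by spreading out $\phi$, we have $|e|\le\|A\|$. Set
\[
U_0(x)=\frac1{4\pi^2}\int_{k^2\le4\tau}\e^{\mathrm ik\cdot x}\,\d k,\qquad U=v_R\star U_0 .
\]
Slow particles exchange a momentum of at most $2\sqrt\tau$. Hence $V_\tau$ is unchanged if $v_R$ is replaced by $U$.

\begin{Lemma}\label{lem:MF}
For $2\le n\le N$,
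\[
\sum_{i=1}^nh_i-\frac\alpha N\sum_{1\le i<j\le n}U(x_i-x_j)\ge ne-2\alpha\tau .
\]
\end{Lemma}

\begin{proof}
We have $U_0\star U_0=U_0$ and $u_0:=U_0(0)=\tau/\pi$. Put
\[
F=\Big\|\sum_jU_0(\cdot-x_j)\Big\|_2^2=\sum_{i,j}U_0(x_i-x_j).
\]
As $v_R$ is an even probability density, $U_0-U$ is positive definite and $|U(0)|\le u_0$. Thus $\sum_{i<j}U(x_i-x_j)\le\frac12(F+nu_0)$.

For real $f\in L^2\cap L^\infty$, the inequality $2\ip{f,|\phi|^2}\le\|f\|_2^2+\|\phi\|_4^4$ shows that $h-\alpha f+\frac\alpha2\|f\|_2^2\ge e$. We use this in the variable $x_i$, with the other positions frozen and $f=\frac1{n-1}\sum_{j\ne i}U_0(\cdot-x_j)$. Summing over $i$ gives
\[
ne\le\sum_ih_i-\alpha\frac{F-nu_0}{n-1}+\frac\alpha2\,\frac{(n-2)F+nu_0}{(n-1)^2}\le\sum_ih_i-\frac{\alpha n}{2(n-1)^2}F+3\alpha u_0 .
\]
The claim follows because $F\ge0$, $n/(n-1)^2\ge1/N$ and $\frac72u_0\le2\tau$.
\end{proof}

The next proposition does not require $R\to0$.

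\begin{Prop}\label{prop:low}
Let Assumption~\ref{ass} hold with $a<a_*$, and let $G$ be a compact self-adjoint operator on $L^2(\R^2)$. Then
\[
\liminf_{N\to\infty}\frac1N\inf\operatorname{spec}\Big(H_N(g,R)+\sum_kG_k\Big)\ge\inf_{\|\phi\|_2=1}\big\{\mathscr E_a(\phi)+\ip{\phi,G\phi}\big\}.
\]
\end{Prop}

\begin{proof}
Take $\mu=1$, so that $\cK\ge N$. For $\theta<1$ close to $1$ we have
\[
Ng_\theta\to a^{(\theta)}:=\Big(\frac1b-\frac\ell{4\pi\theta}\Big)^{-1}<\theta a_* .
\]
Fix such a $\theta$, and fix $\alpha$ and $\rho>0$ with $(1+\rho)a^{(\theta)}<\alpha<\theta a_*$. Let $A$ be bounded and self-adjoint with \emph{bounded momentum transfer}. By this we mean that $\1_\Omega(p)A\1_{\Omega'}(p)=0$ whenever the distance of $\Omega$ and $\Omega'$ exceeds some constant. Put
\[
X=\sum_kA_k-g_\theta\cB,\qquad\mathcal A=\theta(K-K^\uparrow)+X .
\]
We claim that, for every $\delta>0$ and all large $N$,
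\begin{equation}\label{claim}
\mathcal A\ge Ne(\theta,A,\alpha)-\delta\cK .
\end{equation}
In the proof of \eqref{claim}, the constants $C$ depend only on $\|A\|$ and $\rho$.

\smallskip\noindent
\textbf{Localizing the kinetic energy}: let $\Theta_m=\1\{9^m\le\sigma<9^{m+1}\}$ for $m\in\mathbb Z$, so that $\Theta_m=0$ for $m<0$. For large $N$ we have $\Theta_mX\Theta_{m'}=0$ whenever $|m-m'|\ge2$. For $\cB$ this follows from \eqref{offD}, as $v_{ij}$ commutes with $\cK_{ij}$. For $A_k$ it holds because $\sqrt\cK$ is a $1$-Lipschitz function of $p_k$, and its values on two such shells differ by at least $6\sqrt N$.

Fix an integer $J$ and let $\Xi_m=\Theta_m+\dots+\Theta_{m+J-1}$. Each shell lies in $J$ of these windows, and each pair of adjacent shells lies in $J-1$ of them. Hence
\[
\mathcal A-\frac1J\sum_m\Xi_m\mathcal A\,\Xi_m=\frac1J\sum_m\big(\Theta_mX\Theta_{m+1}+\Theta_{m+1}X\Theta_m\big).
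\]
Lemma~\ref{lem:moll} gives $\|\cK^{-1/2}X\cK^{-1/2}\|\le C$. Consequently
\begin{equation}\label{loc}
\mathcal A\ge\frac1J\sum_m\Xi_m\mathcal A\,\Xi_m-\frac CJ\cK .
\end{equation}

\smallskip\noindent
\textbf{A single window}: let $\psi=\Xi_m\psi$ be normalized. Fix $\eps\in(0,\frac12)$ and choose $\tau=9^{m+J}\eps^{-2}$. On the Fourier support of $\psi$,
\[
\sigma\le\eps^2\tau\qquad\text{and}\qquad\tau\le9^J\eps^{-2}\cK/N .
\]
By the first inequality, at most $\eps^2N$ particles are fast. By the second, $\tau\le\cK/9$ as soon as $N\ge9^{J+1}\eps^{-2}$. For such $N$, slow particles do not contribute to $K^\uparrow$, and \eqref{onD} allows us to use \eqref{split}. Together with Lemma~\ref{lem:moll}, this gives for large $N$
\[
\ip{K-K^\uparrow}_\psi\ge\sum_k\ip{p_k^2P_k}_\psi,\qquad g_\theta\ip\cB_\psi\le\frac\alpha N\ip{V_\tau}_\psi+C\eps\ip\cK_\psi .
\]
Moreover, by Cauchy--Schwarz,
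\[
\sum_k\big|\ip{A_k-P_kA_kP_k}_\psi\big|\le2\|A\|\sum_k\|(1-P_k)\psi\|\le2\|A\|\eps N .
\]
Altogether,
\[
\ip{\mathcal A}_\psi\ge\Big\langle\sum_kP_kh_kP_k-\frac\alpha NV_\tau\Big\rangle_\psi-C\eps\ip\cK_\psi .
\]
The operator in the first bracket commutes with every $P_k$, so we may decompose $\psi$ according to the set of slow particles. If this set has $n$ elements, the operator is a compression of the one in Lemma~\ref{lem:MF}. Only values $n\ge(1-\eps^2)N$ occur. Hence
\[
\ip{\mathcal A}_\psi\ge Ne-C\Big(\eps+\frac{9^J}{\eps^2N}\Big)\ip\cK_\psi,
\]
uniformly in $m$. We insert this in \eqref{loc} and use $\sum_m\Xi_m=J$. Taking $J$ large, $\eps$ small and then $N$ large proves \eqref{claim}.

\smallskip\noindent
\textbf{Removing the cut-offs}: by Lemma~\ref{lem:fast}, $K+\sum_kA_k-gV\ge(1-\theta)K+\mathcal A$. For $\delta\le1-\theta$, the claim \eqref{claim} bounds this from below by $N(e-\delta)$.

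For each $n$ there is a self-adjoint $A^{(n)}$ with bounded momentum transfer and
\[
\|A^{(n)}-\min\{W,n\}-G\|\le1/n .
\]
Indeed, $\min\{W,n\}$ is bounded and uniformly continuous, so it is a uniform limit of its convolutions with kernels of compact Fourier support. Likewise, $G$ is the norm limit of $\1\{|p|\le M\}G\1\{|p|\le M\}$ as $M\to\infty$. Choose admissible $\theta_n\to1$ and $\alpha_n\to a$, and let $e_n=e(\theta_n,A^{(n)},\alpha_n)$. The limit inferior in the proposition is then at least $e_n-1/n$ for every $n$.

The numbers $e_n$ are bounded above. Let $\phi_n$ attain $e_n$ up to $1/n$. Since $a<a_*$, \eqref{GN} shows that $\|\nabla\phi_n\|_2$ and $\ip{\min\{W,n\},|\phi_n|^2}$ are bounded. In particular, the densities $|\phi_n|^2$ are tight. Along a subsequence, $\phi_n$ therefore converges to a normalized $\phi$, weakly in $H^1$ and strongly in $L^2\cap L^4$. By lower semicontinuity, $\liminf e_n\ge\mathscr E_a(\phi)+\ip{\phi,G\phi}$ along this subsequence.
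\end{proof}

\subsection{The trial state and the end of the proof}

As in the lower bound, it is enough to correlate one pair at a time.

\begin{Prop}\label{prop:up}
Let $v,g,R$ be as in Assumption~\ref{ass}, with $R\to0$, and let $W$ be any continuous function. For each real normalized $\phi\in C_c^\infty(\R^2)$ there are real, symmetric, normalized Lipschitz functions $\Psi_N$ with $|\Psi_N|\le(a/b)|\phi|^{\otimes N}$ and
\[
\sup_{0<R'\le R}\ip{H_N(g,R')}_{\Psi_N}\le N\mathscr E_a(\phi)+o(N).
\]
\end{Prop}

\begin{proof}
Let $\Phi=\phi^{\otimes N}$. Note that $\ip{\phi^2,v_{R'}\star\phi^2}\to\|\phi\|_4^4$, uniformly in $R'\le R$. If $\ell=0$, then $a=b$ and we can take $\Psi_N=\Phi$.

Let $\ell>0$ and $f_0=a/b=1+a\ell/4\pi$. Let $f(r)$ equal $f_0$ for $r\le R$, equal $1$ for $r\ge N^{-3}$, and be affine in $\log r$ in between. Put
\[
F(x)=f\Big(\min_{i<j}|x_i-x_j|\Big),\qquad\Psi_N=F\Phi/\|F\Phi\|_2 .
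\]
Then $1\le F\le f_0$, and $F=1$ outside the set $S=\{\min_{i<j}|x_i-x_j|\le N^{-3}\}$. A union bound over the pairs gives $\int_S(\Phi^2+|\nabla\Phi|^2)\le CN^{-3}$. In particular, $1\le\|F\Phi\|_2^2\le1+CN^{-3}$.

Almost everywhere $|\nabla F|^2\le2\sum_{i<j}f'(|x_i-x_j|)^2$. Therefore
\[
\int\Phi^2|\nabla F|^2\le\binom N2\frac{4\pi(f_0-1)^2}{\log(N^{-3}/R)}\big(\|\phi\|_4^4+o(1)\big)=\frac N2\,\frac{a^2\ell}{4\pi}\|\phi\|_4^4+o(N).
\]
The cross term in $\int|\nabla(F\Phi)|^2$ is an integral over $S$, so it is $o(1)$ by Cauchy--Schwarz. The term $\int F^2|\nabla\Phi|^2$ and the trap together contribute $N\|\nabla\phi\|_2^2+N\ip{W,\phi^2}+o(1)$. Finally, $F=f_0$ wherever $v_{R'}(x_i-x_j)\ne0$. The interaction thus contributes
\[
-g\binom N2f_0^2\ip{\phi^2,v_{R'}\star\phi^2}=-\frac N2\,\frac{a^2}b\|\phi\|_4^4+o(N).
\]
It remains to note that $a^2(1/b-\ell/4\pi)=a$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:GP}}]
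By taking moduli, cutting off and mollifying, the infimum defining $\chi_W(a)$ may be restricted to real $\phi\in C_c^\infty$. If $a>a_*$, some such $\phi$ has $\|\nabla\phi\|_2^2<\frac a2\|\phi\|_4^4$, and concentrating it by scaling gives $\chi_W(a)=-\infty$. Part (i) now follows from Proposition~\ref{prop:low} with $G=0$ and Proposition~\ref{prop:up}.

For (ii), take $G=\eps|\phi_*\rangle\langle\phi_*|$ with $\eps>0$. Let $\phi_\eps$ attain the infimum in Proposition~\ref{prop:low} up to $\eps^2$. By that proposition and (i), the limit inferior of the average in (ii) is at least
\[
\eps^{-1}\big(\mathscr E_a(\phi_\eps)+\eps|\ip{\phi_\eps,\phi_*}|^2-\eps^2-\chi_W(a)\big)\ge|\ip{\phi_\eps,\phi_*}|^2-\eps .
\]
As $\eps\downarrow0$ we have $\mathscr E_a(\phi_\eps)\to\chi_W(a)$. The compactness argument used above and the uniqueness of $\phi_*$ then give $|\ip{\phi_\eps,\phi_*}|\to1$.
\end{proof}

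\section{Proof of Theorem~\ref{thm:mom}}

From now on $W=W_0$, $v=\varphi\star\varphi$, and $g$ is given by \eqref{g}. The oscillator $h_0=-\Delta+W_0$ has eigenvalues $0,\frac12,1,\dots$. Its ground state is $\phi_0=\mathsf p_1^{1/2}$, and $\|\phi_0\|_4^4=1/8\pi$. For $\eta\in(0,1]$ and $\kappa\in[0,\kappa_*]$, let
\[
\Lambda_\eta(\kappa)=-\kappa\int_{1-\eta}^1\chi\big(a_\kappa(u)\big)\,\d u,\qquad\text{so that }\Lambda_1=\Lambda .
\]

\begin{Lemma}\label{lem:Lambda}
The function $\chi$ is continuous on $[0,a_*]$, with values in $[-\frac12,0]$. Each $\Lambda_\eta$ is non-negative, convex and continuously differentiable on $[0,\kappa_*]$, with $\Lambda_\eta'(0)=0$. Moreover, $\Lambda_\eta'(\kappa_*)/\eta\to\infty$ as $\eta\downarrow0$.
\end{Lemma}

\begin{proof}
By \eqref{GN}, $\chi(a)$ is at least the bottom of the spectrum of $-(1-a/a_*)\Delta+W_0$. That is,
\begin{equation}\label{sqrt}
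\chi(a)\ge-\tfrac12+\tfrac12\sqrt{1-a/a_*}.
\end{equation}
Clearly $\chi(0)=0$, and concentrating $Q/\|Q\|_2$ by scaling shows that $\chi(a_*)=-\frac12$. As an infimum of decreasing affine functions, $\chi$ is non-increasing, concave and upper semicontinuous. Hence it is continuous on $[0,a_*]$, and $|\chi(a)|\le a/2a_*$.

A product of non-negative, non-decreasing convex functions is convex, so $\Lambda_\eta$ is convex. Also $\Lambda_\eta(\kappa)=O(\kappa^2)$. The substitution $a=a_\kappa(u)$ gives
\[
\Lambda_\eta(\kappa)=8\pi\kappa^2\int_{a_\kappa(1-\eta)}^{a_\kappa(1)}\frac{|\chi(a)|}{a^2}\,\d a ,
\]
which is $C^1$ on $(0,\kappa_*]$. By convexity and the quadratic bound, the derivative tends to $0$ at $0$.

Finally, $\Lambda_\eta(\kappa)/\eta\to-\kappa\chi(a_*\kappa/\kappa_*)$ as $\eta\downarrow0$. For each $\kappa<\kappa_*$, convexity and \eqref{sqrt} yield
\[
\liminf_{\eta\downarrow0}\frac{\Lambda_\eta'(\kappa_*)}\eta\ge\frac{\kappa_*/2+\kappa\chi(a_*\kappa/\kappa_*)}{\kappa_*-\kappa}\ge\frac{\kappa\sqrt{1-\kappa/\kappa_*}}{2(\kappa_*-\kappa)} .
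\]
The right-hand side diverges as $\kappa\uparrow\kappa_*$.
\end{proof}

\subsection{Self-similar coordinates}

Fix $t_0\ge1$. For $t\ge t_0$, let $m(t,\cdot)$ be the density of $(B_t^1,\dots,B_t^N)$ weighted by $\exp(g\sum_{i<j}\int_{t_0}^tv(B^i_{t'}-B^j_{t'})\,\d t')$. It is smooth and positive, and it solves
\[
\partial_tm=\Delta m+g\sum_{i<j}v(x_i-x_j)\,m,\qquad m(t_0,\cdot)=\mathsf p_{t_0}^{\otimes N}.
\]
Let $\Phi_0=\phi_0^{\otimes N}$ and define $w$ by
\[
m(t,x)=t^{-N}\Phi_0(y)\,w(s,y),\qquad s=\log t,\quad y=x/\sqrt t .
\]
Using $\nabla\phi_0=-\frac y4\phi_0$ and $\Delta\phi_0=W_0\phi_0$, one finds
\begin{equation}\label{weq}
\partial_sw=-H(s)w,\qquad H(s)=H_N(g,\e^{-s/2}),\qquad w(\log t_0)=\Phi_0 .
\end{equation}
The operator $H(s)$ is a bounded perturbation, smooth in $s$, of a fixed oscillator. Differentiating $\|w(s)\|_2^2$ therefore gives
\begin{equation}\label{upper}
\log\int m(t,x)\,\d x=\log\ip{\Phi_0,w(\log t)}\le\log\|w(\log t)\|_2\le-\int_{\log t_0}^{\log t}E_N(g,\e^{-s/2})\,\d s .
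\end{equation}
Taking $t_0=1$ and bounding the time interval $[0,1]$ in \eqref{replica} trivially, we get
\begin{equation}\label{upperZ}
\log\bE[Z_T^N]\le g\binom N2\|v\|_\infty-L\int_0^1E_N(g,T^{-u/2})\,\d u .
\end{equation}

For lower bounds we use the Donsker--Varadhan inequality \cite{DV75}, which is the analytic form of the tilting argument in \cite{AMV}. Let $\Psi$ be real, normalized and Lipschitz, with compact support. Integration by parts shows that
\[
\int\Psi^2\frac{\Delta w}w=\int\big(\Psi^2|\nabla\log w|^2-2\Psi\nabla\Psi\cdot\nabla\log w\big)\ge-\int|\nabla\Psi|^2 .
\]
Hence
\begin{equation}\label{DV}
\frac{\d}{\d s}\int\Psi^2\log w(s)\ge-\ip{H(s)}_\Psi .
\end{equation}

\subsection{The Gross--Pitaevskii regime}

We prove slightly more than part (ii), as this is needed in Section~\ref{sec:tail}. Fix $\eta,c\in(0,1]$ and define
\begin{equation}\label{Y}
Y_\eta=\E\Big[\mathcal M_{[t_0,t_1]}\,\e^{-|B_{t_1}|^2/2t_1}\Big],\qquad t_0=T^{1-\eta},\quad t_1=cT .
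\end{equation}

\begin{Prop}\label{prop:Y}
If $q/L\to\kappa\in(0,\kappa_*)$, then
\[
L^{-2}\log\bE[Y_\eta^q]\to\Lambda_\eta(\kappa)\qquad\text{and}\qquad L^{-2}\log\bE[Z_T^q]\to\Lambda(\kappa).
\]
\end{Prop}

\begin{proof}
Since $L^q$-norms increase with $q$, we may assume that $q=N$ is an integer. As in \eqref{replica},
\begin{equation}\label{YN}
\bE[Y_\eta^N]=\int\Phi_0(y)\,\e^{-|y|^2/2}\,w(\log t_1,y)\,\d y .
\end{equation}
For $R=T^{-u/2}$, Assumption~\ref{ass} holds with $b=8\pi\kappa\hat\beta^2$ and $\ell=u/2\kappa$. The coupling \eqref{a} is then $a_\kappa(u)$.

\smallskip\noindent
\textbf{Upper bound}: we have
\begin{equation}\label{unif}
E_N(g,T^{-u/2})\ge N\chi\big(a_\kappa(u)\big)-o(N),\qquad\text{uniformly in }u\in[0,1].
\end{equation}
Otherwise this would fail along a sequence on which $u$ converges, contradicting Proposition~\ref{prop:low} and the continuity of $\chi$. Both upper bounds now follow from \eqref{upper} and \eqref{upperZ}.

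\smallskip\noindent
\textbf{Lower bound}: since $v\ge0$, we have $\bE[Z_T^N]\ge\bE[Y_1^N]$. So it suffices to consider $Y_\eta$. Fix $\eps>0$ and points $1-\eta<u_0<\dots<u_n=1$. Put $s_j=u_jL$ for $j<n$, and $s_n=\log t_1=L+O(1)$. For $j<n$, choose a real normalized $\phi^{(j)}\in C_c^\infty$ with
\[
\mathscr E_{a_\kappa(u_j)}(\phi^{(j)})\le\chi\big(a_\kappa(u_j)\big)+\eps .
\]
Let $\Psi^{(j)}$ be the state given by Proposition~\ref{prop:up} for $\phi^{(j)}$ and $R=T^{-u_j/2}$. For large $T$ and all $s\ge s_j$,
\begin{equation}\label{trial}
\ip{H(s)}_{\Psi^{(j)}}\le N\big(\chi(a_\kappa(u_j))+2\eps\big).
\end{equation}

Let $D$ be a closed disc containing the supports of all the $\phi^{(j)}$, and put $\underline w(s)=\min_{D^N}\log w(s)$. The constants $C$ below do not depend on $T$. As $v\ge0$, we have $w(s)\ge\Phi_0$, so $\underline w(s_0)\ge-CN$. For the same reason $w(s+1)\ge(\e^{-h_0})^{\otimes N}w(s)$. The kernel of $\e^{-h_0}$ is bounded below on $D\times D$ by a positive constant, and $|\Psi^{(j)}|\le C^N$. Jensen's inequality thus gives
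\[
\underline w(s+1)\ge\log\int(\Psi^{(j)})^2\,w(s)-CN\ge\int(\Psi^{(j)})^2\log w(s)-CN .
\]
We apply this with $s=s_{j+1}-1$, and we use \eqref{DV} and \eqref{trial} on $[s_j,s_{j+1}-1]$. The result is
\[
\underline w(s_{j+1})\ge\underline w(s_j)-(s_{j+1}-s_j)N\big(\chi(a_\kappa(u_j))+2\eps\big)-CN .
\]
By \eqref{YN}, $\log\bE[Y_\eta^N]\ge\underline w(s_n)-CN$. Summing over $j$, we obtain
\[
\liminf_{T\to\infty}L^{-2}\log\bE[Y_\eta^N]\ge-\kappa\sum_{j<n}(u_{j+1}-u_j)\big(\chi(a_\kappa(u_j))+2\eps\big).
\]
Now let $\eps\downarrow0$, refine the partition, and let $u_0\downarrow1-\eta$.
\end{proof}

\subsection{The log-normal regime}

When $N=o(L)$, the energy is itself $o(N)$, so \eqref{unif} is too coarse. We combine Lemmas~\ref{lem:fast} and~\ref{lem:moll} with the spectral gap instead.

\begin{Prop}\label{prop:weak}
If $2\le N=o(L)$, then, uniformly in $u\in[0,1]$,
\[
E_N(g,T^{-u/2})\ge-(1+o(1))\binom N2\frac g{8\pi(1-u\hat\beta^2)} .
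\]
\end{Prop}

\begin{proof}
Fix $\hat\beta^2<\theta<\theta'<\theta''<1$ and $\rho>0$. Take $\mu=\tau=(Ng)^{-1/2}$, which tends to infinity. For $R=T^{-u/2}$ we have $g_\theta/g\to(1-u\hat\beta^2/\theta)^{-1}$, uniformly in $u$.

Let $K_>=\sum_kp_k^2(1-P_k)$. Then $K^\uparrow\le K_>$ and $\sigma\le2\mu+K_>/N$. The second inequality implies $\sum_k(p_k^2+\sigma)(1-P_k)\le4K_>$, so Lemma~\ref{lem:moll} gives $\cB_\tau\le12NK_>$. By \eqref{onD}, the bound \eqref{split} holds for all $\psi$. Since $Ng_\theta\to0$, Lemma~\ref{lem:fast} yields, for large $T$,
\begin{equation}\label{w1}
gV\le\theta'K_>+(1+\rho)g_\theta V_\tau .
\end{equation}

Let $\mathsf n=1-|\phi_0\rangle\langle\phi_0|$ and $S=|p|\1\{p^2>\mu\}$. We have $S^2\le h_0+\frac12$, so for each $M>0$
\[
\|Sh_0^{-1/2}\1\{h_0>M\}\|^2\le1+\frac1{2M}.
\]
On the other hand, $\|Sh_0^{-1/2}\1\{0<h_0\le M\}\|\to0$ as $\mu\to\infty$, because this spectral projection has finite rank. Hence $\limsup_{\mu\to\infty}\|Sh_0^{-1/2}\mathsf n\|\le1$. As $\phi_0$ is Gaussian, $\|S\phi_0\|_2^2\le C\e^{-\mu}$. Splitting a function into its components parallel and orthogonal to $\phi_0$, we get $\theta'S^2\le\theta''h_0+C\e^{-\mu}$ for large $\mu$. The spectral gap then gives
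\begin{equation}\label{w2}
h_0-\theta'S^2\ge\tfrac12(1-\theta'')\,\mathsf n-C\e^{-\mu}.
\end{equation}

By \eqref{tr1} with $\omega=1$, we have $\|v_{ij}^{1/2}P_iP_j\|^2\le\mu$. By Young's inequality,
\[
\|v_{12}^{1/2}P_1P_2\,\phi_0^{\otimes2}\|_2^2\le\|\1\{p^2\le\mu\}\phi_0\|_4^4=\frac1{8\pi}+o(1).
\]
We decompose the particles $i,j$ along $\phi_0\otimes\phi_0$ and its orthogonal complement, whose projection is at most $\mathsf n_i+\mathsf n_j$. Summing over the pairs, we find
\begin{equation}\label{w3}
V_\tau\le(1+\rho)\binom N2\Big(\frac1{8\pi}+o(1)\Big)+(1+\rho^{-1})\mu N\sum_k\mathsf n_k .
\end{equation}

Now combine \eqref{w1}--\eqref{w3}. Since $g_\theta\mu N\to0$, the total coefficient of $\sum_k\mathsf n_k$ is eventually positive. Also $N\e^{-\mu}=o(N\mu^{-2})=o(N^2g)$. Thus
\[
E_N(g,R)\ge-\big((1+\rho)^2+o(1)\big)\binom N2\frac{g_\theta}{8\pi}.
\]
Let $\rho\downarrow0$ and $\theta\uparrow1$.
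\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:mom}(i)}]
The upper bound follows from \eqref{upperZ} and Proposition~\ref{prop:weak}, because $\int_0^1\hat\beta^2(1-u\hat\beta^2)^{-1}\d u=\lambda^2$.

For the lower bound we use positive correlation of the pairs, as in \cite{CSZ23}, here through an inequality of Ginibre type \cite{Gi70}. Say that a functional of the paths is \emph{of positive type} if it is a mixture, with a finite positive measure, of functionals $\cos X$ with $X$ linear in the paths. This class is closed under products. It contains each $\exp(g\int_0^tv(B^i_s-B^j_s)\,\d s)$, because the Fourier transform of $v$ is non-negative and integrable. For centered jointly Gaussian $X$ and $X'$,
\[
\E[\cos X\cos X']=\E[\cos X]\,\E[\cos X']\cosh(\E[XX'])\ge\E[\cos X]\,\E[\cos X'] .
\]
Functionals of positive type are therefore positively correlated, and \eqref{replica} gives $\bE[Z_T^N]\ge\bE[Z_T^2]^{\binom N2}$. By the Kallianpur--Robbins law \cite{KR53}, the variable $\frac{8\pi}L\int_0^Tv(B^1_t-B^2_t)\,\d t$ converges in law to an exponential variable of mean one. Fatou's lemma now yields $\liminf_{T\to\infty}\bE[Z_T^2]\ge(1-\hat\beta^2)^{-1}=\e^{\lambda^2}$.
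\end{proof}

\subsection{The collapsed regime}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:mom}(iii)}]
Again we may take $q=N$ to be an integer. Let $u_*=1-\frac{8\pi}{a_*}(\kappa-\kappa_*)<1$. For $u\in[0,1]$, the difference $a_\kappa(u)-a_*$ has the sign of $u-u_*$.

\smallskip\noindent
\textbf{Upper bound}: if $u_*\le0$, the trivial estimate $\log\bE[Z_T^N]\le gN^2\|v\|_\infty T$ suffices. Otherwise fix $u\in(0,u_*)$. The bound \eqref{unif} holds on $[0,u]$, with the same proof. By \eqref{upper}, the expectation in \eqref{replica} with time horizon $T^u$ is then at most $\e^{CL^2}$. This remains true for arbitrary starting points. Indeed, the functional is of positive type, and $\E[\cos(X+z)]\le\E[\cos X]$ for every constant $z$. The Markov property now gives $\log\bE[Z_T^N]\le CL^2\lceil T^{1-u}\rceil$. Let $u\uparrow u_*$.

\smallskip\noindent
\textbf{Lower bound}: fix $u\in(\max\{u_*,0\},1)$, and let $H$ be the operator \eqref{HN} with $W=0$ and $R=T^{-u/2}$. Since $a_\kappa(u)>a_*$, Proposition~\ref{prop:up} provides a state $\Psi$ with $\ip H_\Psi\le-c_0N$ for some $c_0>0$. It satisfies $|\Psi|\le C^N\1_{D^N}$ for a fixed disc $D$. Put $w(s)=\e^{-sH}\mathsf p_1^{\otimes N}$ and $s_1=T^{1-u}-1$. We discard the times $[0,T^u]$ in \eqref{replica} and rescale. The proof of \eqref{DV} applies to this $w$ and $H$. Together with Jensen's inequality, it gives
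\[
\log\bE[Z_T^N]\ge\log\int w(s_1)\ge\int\Psi^2\log w(s_1)-CN\ge c_0Ns_1-C'N .
\]
Let $u\downarrow\max\{u_*,0\}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:tail}}\label{sec:tail}

We use the usual tilting step of the G\"artner--Ellis theorem.

\begin{Lemma}\label{lem:GE}
Let $X_T$ be real random variables and $c_T\to\infty$. Suppose that $c_T^{-1}\log\bE[\e^{\kappa c_TX_T}]\to\Gamma(\kappa)$ on an open subinterval of $(0,\infty)$, on which $\Gamma$ is finite and differentiable. Then, for $\kappa$ in this interval and $x<\Gamma'(\kappa)$,
\[
\liminf_{T\to\infty}c_T^{-1}\log\bP(X_T>x)\ge\Gamma(\kappa)-\kappa\Gamma'(\kappa).
\]
\end{Lemma}

\begin{proof}
Under the law tilted by $\e^{\kappa c_TX_T}$, the exponential Chebyshev inequality shows that $X_T\to\Gamma'(\kappa)$ in probability. Undo the tilt on the event $\{|X_T-\Gamma'(\kappa)|<\delta\}$ and let $\delta\downarrow0$.
\end{proof}

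Applied directly to $\log Z_T$, this lemma reaches only $x<\Lambda'(\kappa_*)$. To cover the affine part of $I$, we make the polymer contract and spread out again several times. This is cheap, but it increases the slope of the moment generating function near $\kappa_*$ by a large amount.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:tail}}]
Let first $y\to\infty$ with $y=o(L)$. By Theorem~\ref{thm:mom}(i) and the monotonicity of $L^q$-norms, $y^{-2}\log\bE[Z_T^{\kappa y}]\to\lambda^2\kappa^2/2$ for every $\kappa>0$. Markov's inequality and Lemma~\ref{lem:GE}, with $X_T=y^{-1}\log Z_T$ and $c_T=y^2$, give the last assertion of the theorem. We turn to \eqref{LDP}.

\smallskip\noindent
\textbf{Upper bound}: this follows from Markov's inequality, Theorem~\ref{thm:mom}(ii) and the continuity of $\Lambda$.

\smallskip\noindent
\textbf{A product minorant}: fix $\eps\in(0,1)$. By Lemma~\ref{lem:Lambda}, there is an integer $k\ge1$ such that $\eta=\eps/k$ satisfies
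\begin{equation}\label{steep}
k\Lambda_\eta'(\kappa_*)>x+2\eps .
\end{equation}
Put $t_0=T^{1-\eta}$, $t_1=T/(2k+1)$ and $I_0=[1,t_1]$. For $1\le j\le k$, let $I_j$ be the interval of length $t_1-t_0$ which begins a time $t_1$ after the end of $I_{j-1}$. All these intervals lie in $[0,T]$. If $\mathcal G$ is generated by the noise during $I_0\cup\dots\cup I_k$, then
\[
\bE[Z_T\mid\mathcal G]=\E\big[\mathcal M_{I_0}\cdots\mathcal M_{I_k}\big].
\]
For large $T$ we have $t_0\le t_1/2$, and therefore
\[
\mathsf p_{t_1}(z-z')\ge\frac1{4\pi t_1}\e^{-|z|^2/2t_1}\,\e^{-|z'|^2/2t_1}\ge T^{-\eta}\,\e^{-|z|^2/2t_1}\,\mathsf p_{t_0}(z').
\]
We insert this bound in each of the $k$ gaps. At the end of $I_k$ we insert the factor $\e^{-|z|^2/2t_1}\le1$. The Brownian expectation then factorizes, and
\[
\bE[Z_T\mid\mathcal G]\ge Z':=T^{-\eps}\,Y^{(0)}Y^{(1)}\cdots Y^{(k)} .
\]
The factors are independent, since they depend on the noise in disjoint time intervals. In the notation \eqref{Y}, with $c=1/(2k+1)$, the first has the law of $Y_1$ and the others have the law of $Y_\eta$.

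\smallskip\noindent
\textbf{Lower bound}: by Proposition~\ref{prop:Y}, for $\kappa\in(0,\kappa_*)$,
\[
L^{-2}\log\bE[(Z')^{\kappa L}]\to\Gamma(\kappa):=\Lambda(\kappa)+k\Lambda_\eta(\kappa)-\eps\kappa .
\]
We have $\Gamma'(0)<0$, and $\Gamma'(\kappa_*)>x+\eps$ by \eqref{steep}. Hence $\Gamma'(\kappa)=x+\eps$ for some $\kappa\in(0,\kappa_*)$. Since $\Lambda_\eta\ge0$, Lemma~\ref{lem:GE} gives
\begin{equation}\label{Zprime}
\liminf_{T\to\infty}L^{-2}\log\bP(Z'>2T^x)\ge\Lambda(\kappa)-\kappa x-2\eps\kappa\ge-I(x)-2\eps\kappa_* .
\end{equation}
It remains to pass from $Z'$ to $Z_T$. Let $q=\kappa_*L/2$. By the conditional Jensen inequality and H\"older's inequality,
\[
T^x\,\bP(Z'>2T^x)\le\bE[(Z'-T^x)_+]\le\bE[(Z_T-T^x)_+]\le\bE[Z_T^q]^{1/q}\,\bP(Z_T>T^x)^{1-1/q}.
\]
By Theorem~\ref{thm:mom}(ii), $\bE[Z_T^q]^{1/q}=\e^{O(L)}$. So \eqref{Zprime} also holds with $\bP(Z_T>T^x)$ in place of $\bP(Z'>2T^x)$. Letting $\eps\downarrow0$ completes the proof.
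\end{proof}

\begin{thebibliography}{CNZ25}\small

\bibitem[AMV]{AMV} S.~Adams, C.~Mukherjee and Q.~Vogel. Commutative diagram of the Gross--Pitaevskii approximation. arXiv preprint, first version November 2019.

\bibitem[CSZ17]{CSZ17} F.~Caravenna, R.~Sun and N.~Zygouras. Universality in marginally relevant disordered systems. \emph{Ann. Appl. Probab.} 27 (2017).

\bibitem[CSZ23]{CSZ23} F.~Caravenna, R.~Sun and N.~Zygouras. The critical 2d stochastic heat flow is not a Gaussian multiplicative chaos. \emph{Ann. Probab.} 51 (2023).

\bibitem[CN25]{CN25} C.~Cosco and S.~Nakajima. High moments of 2d directed polymers up to quasi-criticality. Preprint (2025).

\bibitem[CNZ25]{CNZ25} C.~Cosco, S.~Nakajima and O.~Zeitouni. The maximum of the two dimensional Gaussian directed polymer in the subcritical regime. Preprint (2025).

\bibitem[CZ23]{CZ23} C.~Cosco and O.~Zeitouni. Moments of partition functions of 2D Gaussian polymers in the weak disorder regime I. \emph{Comm. Math. Phys.} 403 (2023).

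\bibitem[CZ24]{CZ24} C.~Cosco and O.~Zeitouni. Moments of partition functions of 2D Gaussian polymers in the weak disorder regime II. \emph{Electron. J. Probab.} 29 (2024).

\bibitem[DT21]{DT21} S.~Das and L.-C.~Tsai. Fractional moments of the stochastic heat equation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).

\bibitem[DV75]{DV75} M.~D.~Donsker and S.~R.~S.~Varadhan. On a variational formula for the principal eigenvalue for operators with maximum principle. \emph{Proc. Natl. Acad. Sci. USA} 72 (1975).

\bibitem[Dy57]{Dy57} F.~J.~Dyson. Ground-state energy of a hard-sphere gas. \emph{Phys. Rev.} 106 (1957).

\bibitem[FS26]{FS26} R.~L.~Frank and R.~Seiringer. Large particle number asymptotics for point-interacting bosons in the plane. arXiv:2611.06669.

\bibitem[GN25]{GN25} S.~Ganguly and K.~Nam. Sharp moment and upper tail asymptotics for the critical 2d Stochastic Heat Flow. arXiv:2507.22029.

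\bibitem[Gi70]{Gi70} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16 (1970).

\bibitem[HS04]{HS04} H.-W.~Hammer and D.~T.~Son. Universal properties of two-dimensional boson droplets. \emph{Phys. Rev. Lett.} 93 (2004).

\bibitem[JV]{JV} L.~Junge and F.~L.~A.~Visconti. Derivation of Hartree theory for two-dimensional attractive Bose gases in almost Gross--Pitaevskii regime. arXiv preprint.

\bibitem[KR53]{KR53} G.~Kallianpur and H.~Robbins. Ergodic property of the Brownian motion process. \emph{Proc. Natl. Acad. Sci. USA} 39 (1953).

\bibitem[LL69]{LL69} J.-M.~L\'evy-Leblond. Nonsaturation of gravitational forces. \emph{J. Math. Phys.} 10 (1969).

\bibitem[Le15]{Le15} M.~Lewin. Mean-field limit of Bose systems: rigorous results. Proceedings of the International Congress on Mathematical Physics (2015).

\bibitem[LNR17]{LNR17} M.~Lewin, P.~T.~Nam and N.~Rougerie. A note on 2D focusing many-boson systems. \emph{Proc. Amer. Math. Soc.} 145 (2017).

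\bibitem[LW26]{LW26} X.-M.~Li and T.-C.~Wang. Near-optimal bounds for the critical 2d SHF and the delta-Bose gas. arXiv:2611.03191.

\bibitem[LSS05]{LSS05} E.~H.~Lieb, R.~Seiringer and J.~P.~Solovej. Ground-state energy of the low-density Fermi gas. \emph{Phys. Rev. A} 71 (2005).

\bibitem[LSY01]{LSY01} E.~H.~Lieb, R.~Seiringer and J.~Yngvason. A rigorous derivation of the Gross--Pitaevskii energy functional for a two-dimensional Bose gas. \emph{Comm. Math. Phys.} 224 (2001).

\bibitem[LS01]{LS01} E.~H.~Lieb and J.~P.~Solovej. Ground state energy of the one-component charged Bose gas. \emph{Comm. Math. Phys.} 217 (2001).

\bibitem[LZ23]{LZ23} D.~Lygkonis and N.~Zygouras. Moments of the 2D directed polymer in the subcritical regime and a generalisation of the Erd\H{o}s--Taylor theorem. \emph{Comm. Math. Phys.} 401 (2023).

\bibitem[NR20]{NR20} P.~T.~Nam and N.~Rougerie. Improved stability for 2D attractive Bose gases. \emph{J. Math. Phys.} 61 (2020).

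\bibitem[NS07]{NS07} Y.~Nishida and D.~T.~Son. Nonrelativistic conformal field theories. \emph{Phys. Rev. D} 76 (2007).

\bibitem[We83]{We83} M.~I.~Weinstein. Nonlinear Schr\"odinger equations and sharp interpolation estimates. \emph{Comm. Math. Phys.} 87 (1983).

\end{thebibliography}
\end{document}
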